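# Left-orderable 3-manifolds carry co-oriented essential laminations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed orientable irreducible 3-manifold with left-orderable fundamental group contains a co-oriented essential lamination. For a non-Haken hyperbolic manifold we obtain a co-oriented taut foliation whenever the group acts on the line so that no non-abelian free subgroup has a fixed point.

## 1. Introduction

Throughout, $M$ is a closed, connected, orientable, irreducible 3-manifold and $G=\pi_1(M)$. The trivial group is not counted as left-orderable.

The L-space conjecture [BGW, Ju] predicts that $M$ has a co-oriented taut foliation if $G$ is left-orderable. In particular, $M$ should contain an essential lamination. The problem of recovering foliations and laminations from one-dimensional actions is older; see the remarks following Question 2.1 in [Ca1]. There are infinitely many hyperbolic manifolds with no taut foliation [RSS], and even with no essential lamination [Fe].

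**Previous results.** Left-orderability is known to give a taut foliation in these cases:

- $b_1(M)>0$ (Gabai [G1]);
- Seifert manifolds (Boyer–Rolfsen–Wiest [BRW]) and graph manifolds (Boyer–Clay [BC1]);
- Heegaard genus two (Li [Li], after work of S. Rasmussen).

Baik–Hensel–Wu [BHW] construct *singular* foliations from orders. For the special class of uniform orders, Calegari–Loukidou [CaL] construct zippers, which they relate to pseudo-Anosov flows. To my knowledge, it was open whether an arbitrary left order forces any essential lamination to exist.

**Theorem A.** *If $G$ is left-orderable, then $M$ contains a co-oriented essential lamination. If $M$ is hyperbolic, the leaves can be taken to be minimal surfaces.*

**Theorem B.** *Let $M$ be hyperbolic and non-Haken. Suppose $G$ acts on $\mathbb R$, preserving orientation, with no global fixed point.*

1. *$M$ has a co-oriented essential lamination such that the fundamental group of each complementary region fixes a point of $\mathbb R$.*
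2. *If no non-abelian free subgroup of $G$ fixes a point, then $M$ has a co-oriented taut foliation and is not an L-space.*

Point stabilisers of $\widetilde{PSL}_2(\mathbb R)$ acting on $\mathbb R$ are solvable, so we obtain the following.

**Corollary C.** *If $M$ is hyperbolic and non-Haken and $G$ embeds in $\widetilde{PSL}_2(\mathbb R)$, then $M$ has a co-oriented taut foliation.*

We do not prove that every left order gives a taut foliation. Complementary regions with non-abelian fundamental group are not shown to be taut sutured manifolds.

**Method.** Our argument loosely resembles the cofinal-or-bounded strategy of Clay and Lu [CL], which builds on [BC2]. There, a bounded peripheral subgroup has a supremum, which yields a new invariant structure. Cofinality is ruled out by an identity among conjugates that all have the same sign.

We work with a geometric hull of the positive cone. If the hull were cofinal, meaning all of $\mathbb H^3$, finitely many orbits of strictly negative energy changes would sum to zero (§3). So the hull is proper. The supremum of the energy-minimising regions it supports then has nested translates (§4), and their boundaries form the lamination (§5).

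The exchange arguments follow Meeks–Yau [MY]. The treatment of limits of least-area discs follows Hass–Scott [HS] and Gabai [G2]. Nested translates of minimisers also appear in the theory of plane-like minimisers [CdL].

**Background.** Following [GO], a nonempty lamination is *essential* if it has no sphere leaf, no torus leaf bounding a solid torus, and its closed complementary regions are irreducible with incompressible and end-incompressible boundary. Its leaves and complementary regions are then $\pi_1$-injective.

We use the maximum principle, the convex hull property and the monotonicity formula for minimal surfaces, together with three theorems.

**(S)** [Sc] Two-sided stable minimal surfaces in $\mathbb H^3$ have universally bounded curvature at distance at least $1$ from their boundaries. Hence sequences of embedded ones subconverge, away from their boundaries, to minimal laminations.

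**(MY)** [MY] Let $K\subset\mathbb H^3$ be a compact 3-ball bounded by finitely many smooth pieces of non-negative mean curvature, meeting transversely at interior angles less than $\pi$. A smooth simple closed curve in $\partial K$ bounds a disc of least area in $K$. This disc is embedded and minimal, and it is either properly embedded or contained in $\partial K$. In a round ball, disjoint curves have disjoint least-area discs.

**(MSY)** [MSY, Theorem 1, Remark 3.27 and §6] Let $N$ be compact and orientable with strictly mean convex boundary. Let $\Sigma_k$ be closed embedded surfaces of bounded area and genus, with areas within $o(1)$ of the infima over their isotopy classes. Then a subsequence converges as varifolds to $\sum n_jS_j$, where the $S_j$ are disjoint closed embedded minimal surfaces. For large $k$, after disc surgeries and deletion of components of negligible area, $\Sigma_k$ is isotopic to a surface with $n_j$ parallel sheets over each $S_j$.

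Until the proof of Theorem A, we assume $M=\mathbb H^3/G$ is hyperbolic and fix a left order on $G$.

## 2. Minimising regions

Fix $\varepsilon>0$. For a compact surface $S$, put
$$E(S)=-\chi(S)+\varepsilon\operatorname{area}(S).$$
This is additive under gluing along circles. A closed connected orientable surface has $E<0$ exactly when it is a sphere of area less than $2/\varepsilon$.

Let $O$ be an open round ball or all of $\mathbb H^3$. A *region* in $O$ is a relatively closed 3-dimensional submanifold $P\subset O$ with piecewise smooth boundary $\partial P\subset O$. We allow $P=\emptyset$ and $P=O$. Write $P^\circ$ for its interior and $P^c=O\setminus P^\circ$.

A *competitor* for $P$ is a region $P'$ that equals $P$ outside a compact subset of $O$ and whose boundary has no sphere component. The difference $E(\partial P')-E(\partial P)$ is then well defined. We call $P$ *minimising* if $\partial P$ is smooth with no compact component and this difference is non-negative for every competitor.

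If $P$ is minimising, then so is $P^c$, and $\partial P$ is a stable minimal surface. The inequality is strict for a competitor with a corner, since rounding the corner saves area.

A *patch* is a minimising region in a ball $O$. Its *rim* is $\operatorname{rim}P=\overline P\cap\partial O$. The closure of every component of a patch meets the rim.

**Lemma 1.** *Let $O$ be a ball and let $\Gamma_+,\Gamma_-\subset\partial O$ be disjoint compact sets. There is a patch $P$ in $O$ with $\operatorname{rim}P\cap\Gamma_-=\emptyset$ and $\operatorname{rim}P^c\cap\Gamma_+=\emptyset$.*

*Proof.* We may assume both sets are nonempty. We reduce to a problem for closed surfaces. Write $\partial O=R_+\cup A\cup R_-$, where $\Gamma_\pm\subset\operatorname{int}R_\pm$ and $A$ is a union of disjoint annuli, each joining $R_+$ to $R_-$.

Use polar coordinates with $O=\{\rho<r\}$, and choose $L$ with $\pi L^2>2/\varepsilon$. Choose a smooth $h\geq0$ on $S^2$, supported in $A$ and equal to $3L$ near the cores of $A$, whose Hessian vanishes on its zero set. Give $\mathbb R^3$ the metric $d\rho^2+\psi(\rho)^2d\theta^2$, where $\psi$ is convex and equals $\sinh$ on $[0,r]$. This metric has non-positive curvature. On the tangent planes of the graph $\rho=r+h(\theta)$,
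$$\operatorname{Hess}(\rho-h)=\psi\psi'\,d\theta^2-\operatorname{Hess}_{S^2}h+2(\psi'/\psi)\,dh^2 .$$
So $N_0=\{\rho\leq r+h\}$ has strictly convex boundary if $\psi$ grows fast enough.

Let $T$ be a once-holed torus. Attach a copy of $T\times I$, along $\partial T\times I$, to each annulus at height $r+3L$, and smooth the corners. The resulting manifold $N$ is homotopy equivalent to a wedge of tori, so every sphere in it is null-homologous. Its boundary splits as $\partial_+N\sqcup\partial_-N$, with $R_\pm\subset\partial_\pm N$. Extend the metric from $N_0\cap\{\rho\leq r+2L\}$ to $N$ so that $\partial N$ is strictly mean convex. A conformal change near the rest of the boundary achieves this.

Minimise $\chi_-+\varepsilon\operatorname{area}$ over closed surfaces homologous mod 2 to $\partial_+N$. Here $\chi_-$ is the sum of $\max(0,-\chi)$ over components. After deleting null-homologous unions of components, a minimising sequence satisfies the hypotheses of (MSY). Disc surgeries do not increase $\chi_-$. Hence the union $\Sigma$ of the $S_j$ with $n_j$ odd is a minimiser. It has no sphere component. Let $P$ be the intersection with $O$ of the region between $\partial_+N$ and $\Sigma$. The rim conditions hold, and the minimal surface $\partial P$ has no compact component.

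A competitor for $P$ gives a closed surface $\Sigma'$. Choose a concentric ball $O'\Subset O$ containing the modification, with boundary transverse to $\Sigma$. Any sphere of $\Sigma'$ contains a component of $\Sigma\setminus O'$. On that component, $\rho$ has no interior local maximum below $r+2L$. The component therefore reaches $\rho=r+L$, and has area at least $\pi L^2$ by monotonicity. So all spheres of $\Sigma'$ have positive energy. Deleting them shows $E(\Sigma')\geq E(\Sigma)$. ∎

**Lemma 2.** *Let $P_k$ be minimising in $O_k$, where every compact set lies in almost all $O_k$. A subsequence converges smoothly on compact sets, with boundary of multiplicity one, to a minimising region in $\mathbb H^3$.*

*Proof.* By (S), the boundaries subconverge to a minimal lamination. Its leaves are complete and non-compact with bounded curvature, so they have infinite area.

Suppose two sheets of $\partial P_k$ converge to the same point of a leaf. Choose an embedded disc $\sigma$ in that leaf, containing the point, with area greater than $1/\varepsilon$. For large $k$, two adjacent sheets are graphs over $\sigma$. Replace them by the thin annulus between their boundaries. This creates no sphere and changes the energy by $2-2\varepsilon\operatorname{area}(\sigma)+o(1)<0$, a contradiction. So the limit is a region and the multiplicity is one.

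A competitor for the limit induces modifications of $P_k$ with the same energy change up to $o(1)$. The only possible spheres in these have diameter tending to infinity, hence positive energy, and can be deleted. So the limit is minimising. ∎

**Lemma 3.**

(a) *Let $P$ be minimising in $O$. Let $D\subset O$ be an embedded disc of area less than $1/\varepsilon$ with $c=\partial D\subset\partial P$. Suppose a collar of $c$ in $D$ meets $\partial P$ only in $c$. Then $c$ bounds a disc in $\partial P$ of area at most $\operatorname{area}(D)$.*

(b) *Let $P_i$ be minimising in $O_i$, $i=1,2$, with transverse boundaries. No circle of $\partial P_1\cap\partial P_2$ bounds a disc of area less than $1/\varepsilon$ in either boundary.*

*Proof.* (a) Make $D$ transverse to $\partial P$, at arbitrarily small cost in area. We induct on the number of interior intersection circles.

Suppose there are none. Compressing $\partial P$ along $D$ changes the energy by $-2+2\varepsilon\operatorname{area}(D)+o(1)<0$, so it must create a sphere. Since $\partial P$ has no compact component, $c$ bounds a disc $D'\subset\partial P$. Replacing $D'$ by $D$ gives a competitor, so $\operatorname{area}(D')\leq\operatorname{area}(D)$.

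In general, by induction, each interior circle bounds a disc in $\partial P$ no larger than the subdisc it bounds in $D$. If one of these discs contains $c$, we are done. Otherwise take an innermost one, substitute it for the corresponding subdisc of $D$, and push it off $\partial P$. This reduces the number of circles at arbitrarily small cost in area.

(b) Suppose such a circle exists. Its convex hull is compact in $O_1\cap O_2$ and contains finitely many intersection circles. Among the discs that these bound in either surface, choose one of least area, say $D\subset\partial P_2$. It lies in the convex hull, and its interior misses $\partial P_1$. By (a) and the choice of $D$, the circle $\partial D$ bounds a disc of equal area in $\partial P_1$. Replacing that disc by $D$ gives a competitor for $P_1$ with equal energy and a corner, a contradiction. ∎

**Lemma 4.** *If $P_i$ is minimising in $O_i$, $i=1,2$, then $P_1\cap P_2$ has no compact component.*

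*Proof.* A compact component has a compact neighbourhood in $O_1\cap O_2$ whose frontier misses $P_1\cap P_2$. Move $P_2$ by a small isometry so that the interiors overlap in this neighbourhood and the boundaries are transverse. There is still a compact component $W$. Write $\partial W=F_1\cup F_2$ with $F_i\subset\partial P_i$.

Removing $W$ from $P_1$ changes the energy by $E(F_2)-E(F_1)$. Removing it from $P_2$ changes the energy by the opposite amount. So one of the two changes is non-positive.

Any sphere created in this way is cut by intersection circles into pieces, at least two of which are discs. By Lemma 3(b) it has area at least $2/\varepsilon$, so deleting it does not increase the energy. A corner remains on a non-compact component. This contradicts minimality. ∎

## 3. The hull of the positive cone is proper

For an open set $V\subset\mathbb H^3$, consider all finite sequences of patches $P_1,\dots,P_n$ satisfying
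$$\operatorname{rim}P_j\subset V\cup P_1^\circ\cup\dots\cup P_{j-1}^\circ\qquad(1\leq j\leq n).\tag{1}$$
Let $\operatorname{hull}(V)$ be the union of $V$ and the interiors of all these patches. The hull is open, monotone in $V$, and commutes with isometries. Moreover, for every patch $P$,
$$\operatorname{rim}P\subset\operatorname{hull}(V)\ \Longrightarrow\ \overline P\subset\operatorname{hull}(V).\tag{2}$$
Indeed, the rim is compact, so concatenating finitely many sequences shows that $P^\circ$ lies in the hull. Applying this to small isometric translates of $P$ covers $\partial P$.

Fix a ball $\Omega$ whose $G$-translates cover $\mathbb H^3$, and put $U_0=\bigcup_{g>1}g\Omega$.

**Proposition 5.** $\operatorname{hull}(U_0)\neq\mathbb H^3$.

*Proof.* Suppose otherwise. By compactness there is a sequence satisfying (1), for $V=U_0$, with $\overline\Omega\subset U_0\cup\bigcup_jP_j^\circ$.

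**Step 1: an ordered covering.** Given $x\in g\overline\Omega$, let $g'\geq g$ be the largest of the finitely many elements with $x\in g'\overline\Omega$. Then $g'^{-1}x\in\overline\Omega\setminus U_0$, so $x\in g'P_j^\circ$ for some $j$.

Say that $gP_i$ is *earlier* than $g'P_j$ if $g>g'$, or if $g=g'$ and $i<j$. This is a $G$-invariant total order on a locally finite indexed family of patches. By the preceding paragraph and (1):

- the interiors of the patches cover $\mathbb H^3$;
- the rim of each patch is covered by the interiors of earlier patches.

By residual finiteness, choose a finite-index normal subgroup $G'\subset G$ such that the closed ball of each patch embeds in $\mathbb H^3/G'$. Move one patch in each $G'$-orbit by a small generic isometry, and extend equivariantly. Both properties persist, and the boundaries are now in general position.

For a patch $P$ in the family, let $X_P$ be the union of the closures of all earlier patches, and put $X_P^+=X_P\cup\overline P$. All rims involved lie in the interiors of these sets. So they are regions bounded by pieces of minimal surfaces. They have no bounded component, because the earliest patch meeting one would have a rim point there.

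For a closed set $X$, write $\widehat X$ for its union with its bounded complementary components.

**Step 2: the energy changes sum to zero.** For each patch $Q$, only finitely many bounded components of $\mathbb H^3\setminus X_Q^+$ have closure meeting $\overline Q$. Hence the *increment*
$$I_Q=\widehat{X_Q^+}\setminus\widehat{X_Q}$$
is bounded. There are finitely many $G'$-orbits of patches, so the increments form a locally finite family, and the components just mentioned have diameter at most some constant $d$. The increments are pairwise disjoint.

They also cover $\mathbb H^3$. To see this, let $K$ be a bounded complementary component of any $X_P$ or $X_P^+$. Let $Q$ be the last patch in that union whose closure meets $\overline K$. Then $K$ is a complementary component of $X_Q^+$, so its diameter is at most $d$. Thus whether a point $x$ lies in $\widehat{X_P}$ or $\widehat{X_P^+}$ depends only on which of the finitely many patches within distance $d+1$ of $x$ are included. The point enters when one particular patch is added, so it lies in that patch's increment.

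Put $\delta(P)=E(\partial\widehat{X_P^+})-E(\partial\widehat{X_P})$. Then
$$\sum_{P\bmod G'}\delta(P)=0.\tag{3}$$
Indeed, triangulate $\mathbb H^3$, invariantly under $G'$, so that the closures of the increments are subcomplexes. The energy is a sum of contributions from open cells of dimension at most two. Such a cell enters the boundary with the first increment adjacent to it and leaves with the last. Its two contributions cancel in (3).

**Step 3: $\delta(P)<0$ whenever $I_P\neq\emptyset$.** This will contradict (3). Let $O$ be the ball of $P$ and put $X_0=\widehat{X_P}$. We first show that
$$P\cap X_0\text{ has no compact component.}\tag{4}$$
Suppose $W$ is one. If $W$ meets $X_P$, let $Q$ be the earliest patch whose closure meets $W$. Then $\operatorname{rim}Q$ misses $W$. So $W$ contains a compact component of $P\cap Q$, contrary to Lemma 4. If $W$ misses $X_P$, it lies in the interior of $X_0$. It is then a compact component of $P$, which is impossible. This proves (4).

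The closure of $P\setminus X_0$ is compact in $O$ and has finitely many components. Add them to $X_0$ one at a time, filling bounded complementary components after each addition, and skipping components already filled in. This process ends at $\widehat{X_P^+}$. It suffices to show that each step $X\mapsto\widehat{X\cup J}$ strictly decreases the energy.

Write $\partial J=F\cup F'$, with $F\subset\partial P$ and $F'\subset\partial X_0$. Call the components of $F$ *faces*. Each face has nonempty boundary.

Let $K$ be the closure of a bounded complementary component of $X\cup J$. Its boundary is connected, since $X\cup J$ has no bounded component. Write $\partial K=F_K\cup F_K'$, where $F_K$ is a nonempty union of faces and $F_K'\subset\partial X$. Call $K$ *small* if $E(\partial K)<0$. Let $F_s$ be the union of the $F_K$ over small $K$, and let $F_o$ be the union of the other faces. Since $X$ has no bounded complementary component, $F_o\neq\emptyset$.

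*First inequality.* Remove $J$ from $P$, but retain a thin collar of $F_s$ in $J$. Call the resulting region $P'$. Every component of $P'$ contains a component of $P\cap X_0$, so is non-compact by (4). Every component of $P'^c$ contains a component of $P^c$, because $F_o\neq\emptyset$, so is also non-compact. Hence $\partial P'$ has no compact component, and $P'$ is a competitor. It has a corner along $\partial F_o$ that does not depend on the collar. Letting the collar thickness tend to zero gives
$$E(F_o)<E(F')+E(F_s).\tag{5}$$

*Second inequality.* We claim that for every small $K$,
$$E(F_K)\leq E(F_K').\tag{6}$$
Here $K$ is a ball whose boundary has area less than $2/\varepsilon$. Locally it is an intersection of complements of patches, so (MY) applies.

Let $c$ be a smooth simple closed curve in the interior of a face $f\subset F_K$. A least-area disc $D$ for $c$ in $K$ has area less than $1/\varepsilon$. By the convex hull property, $D\subset O$. Either $D\subset f$, or Lemma 3(a) applies. In both cases $c$ bounds a disc $D_c\subset\partial P$ with $\operatorname{area}(D_c)\leq\operatorname{area}(D)$.

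The disc $D_c$ misses $X_P$. Otherwise, let $Q$ be the earliest patch whose closure meets it. Then $\operatorname{rim}Q$ misses $D_c$ and $\overline Q$ misses $c$. So $\partial Q$ meets $D_c$ in circles, contrary to Lemma 3(b). Since $c$ lies outside $X_0$, so does $D_c$, and therefore $D_c\subset f$. As $c$ was arbitrary, $f$ is a disc.

Suppose $F_K$ consists of $k$ discs. If $k\geq2$, then
$$E(F_K)-E(F_K')\leq-k+(2-k)+\varepsilon\operatorname{area}(\partial K)<0.$$
If $k=1$, then $F_K'$ is also a disc. Letting $c$ tend to $\partial f$ gives $\operatorname{area}(F_K)\leq\operatorname{area}(F_K')$. This proves (6).

Components $K$ that are not small have $E(\partial K)\geq0$. By (6) and (5), the energy change of the step is therefore
$$
\begin{aligned}
E(F_o)+E(F_s)-E(F')-\sum_K E(\partial K)
&\leq E(F_o)-E(F')-\sum_{K\text{ small}}E(F_K')\\
&\leq E(F_o)-E(F')-E(F_s)<0.
\end{aligned}
$$
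This completes Step 3 and the proof. ∎

## 4. A region with nested translates

**Proposition 6.** *There is a minimising region $Z$ in $\mathbb H^3$, with $\emptyset\neq Z\neq\mathbb H^3$, such that $gZ\subset Z$ for all $g>1$.*

*Proof.* Put $U=\operatorname{hull}(U_0)$ and $V=\operatorname{hull}(\bigcup_{g\leq1}g\Omega)$. Then $U\cup V=\mathbb H^3$, and $gU\subset U$ for $g>1$.

Proposition 5 gives $U\neq\mathbb H^3$. For any $g_1>1$ we have $\bigcup_{g\leq1}g\Omega\subset g_1\bigcup_{g<1}g\Omega$. So Proposition 5 for the opposite order gives $V\neq\mathbb H^3$.

Let $\mathcal C$ be the set of limits, as in Lemma 2, of patches whose closures lie in $U$. Each member of $\mathcal C$ has interior in $U$, and $g\mathcal C\subset\mathcal C$ for $g>1$. We show that $\mathcal C$ has a largest member.

Choose $Z_1,Z_2,\ldots\in\mathcal C$ whose interiors cover the interiors of all members. Exhaust each $Z_i^\circ$ by compact sets $C_{i,n}$, and exhaust $\mathbb H^3$ by balls $O_n$. For $i\leq n$, choose a patch $Q_{i,n}$, in a ball containing $\overline{O_n}$, with $C_{i,n}\subset Q_{i,n}$ and $\overline{Q_{i,n}}\subset U$.

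Apply Lemma 1 in $O_n$ to the disjoint compact sets
$$\Gamma_-=\partial O_n\setminus U,\qquad
\Gamma_+=(\partial O_n\setminus V)\cup\bigcup_{i\leq n}(\partial O_n\cap Q_{i,n}).$$
Call the resulting patch $P_n$. By (2), $\overline{P_n}\subset U$ and $P_n^c\subset V$. The set $P_n^c\cap Q_{i,n}$ is compact, hence empty by Lemma 4.

A subsequential limit $Z\in\mathcal C$ of the $P_n$ therefore contains every $Z_i^\circ$, and so contains every member of $\mathcal C$. In particular $gZ\subset Z$ for $g>1$. Finally, $\mathbb H^3\setminus V\subset Z$ and $Z^\circ\subset U$, so $Z$ is nonempty and proper. ∎

Let $\mathcal Z$ be the closure of $\{gZ:g\in G\}$ under smooth convergence on compact sets. By Lemma 2 it is a compact family of minimising regions. It is totally ordered by inclusion. By the maximum principle, if two of its boundaries meet, they share the component through that point, and the two regions lie on the same side of it.

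Thus $\bigcup_{Y\in\mathcal Z}\partial Y$ is a closed, $G$-invariant, disjoint union of complete minimal surfaces of bounded curvature. It descends to a nonempty lamination $\Lambda_\varepsilon$ of $M$. The normal pointing into $Y$ is well defined and $G$-invariant. It is continuous by the multiplicity-one convergence in Lemma 2. So **$\Lambda_\varepsilon$ is co-oriented.**

## 5. The lamination is essential for small $\varepsilon$

Let $\Lambda$ be any lamination of $M$ by minimal surfaces of bounded curvature. Its leaves have Gauss curvature at most $-1$, so none is a sphere or a torus. By the maximum principle no leaf lifts to a bounded subset of $\mathbb H^3$. So no leaf lies in a ball, and the complementary regions are irreducible.

We use the usual decomposition of the complement [GO]. Sheets that are close are nearly parallel. Hence we can choose compact connected *cores* in finitely many closed complementary regions, so that the rest of the complement is an $I$-bundle with fibres as short as we like. The cores meet this bundle in vertical annuli. After enlarging the cores, every bundle component adjacent to a core has non-compact base. The fibre length tends to zero along the ends of such a base, since $M$ has finite volume.

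A *monogon* in a core is a disc bounded by one vertical fibre and one arc in the horizontal boundary.

Suppose the leaves are $\pi_1$-injective. A disc in a leaf cannot contain a non-compact wall of the bundle, so the horizontal boundary of each core is incompressible. If a vertical annulus is inessential, both its boundary circles bound discs in that horizontal boundary, and the core is $D^2\times I$. Thus:

$(*)$ *Each core is $D^2\times I$, or has incompressible horizontal boundary and $\pi_1$-injective vertical annuli.*

Now take $\varepsilon_n\to0$. The bound in (S) does not depend on $\varepsilon$. So we may assume that $\Lambda_n=\Lambda_{\varepsilon_n}$ converges to a nonempty minimal lamination $\Lambda_\infty$, in the Hausdorff topology and smoothly along leaves.

**Lemma 7.** *Every leaf of the lift of $\Lambda_\infty$ to $\mathbb H^3$ is an increasing union of least-area discs. In particular, it is a plane.*

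*Proof.* Let $Y$ be minimising in $\mathbb H^3$. Let $B$ be a closed round ball with $\partial B$ transverse to $\partial Y$ and $\varepsilon\operatorname{area}(\partial B)<1$. By Lemma 3(a), each circle of $\partial Y\cap\partial B$ bounds a disc in $\partial Y$ of area at most $\operatorname{area}(\partial B)$. By strict convexity, these discs are exactly the components of $\partial Y\cap B$. They have least area, because the disjoint discs given by (MY) form a competitor.

Now let $x$ lie on a lifted leaf $L$ of $\Lambda_\infty$. Choose $x_n\to x$ on lifted leaves of $\Lambda_n$. Let $B$ be a ball about $x$ with boundary transverse to $L$, and let $S$ be the component through $x$ of $L\cap B$, in the leaf topology.

Apply the first paragraph to a larger ball. The components through $x_n$ have bounded area and curvature. It follows that $S$ is compact and that, for large $n$, the component in $B$ through $x_n$ is a finite cover of $S$ under normal projection. The surface $S$ is two-sided, being properly embedded in a ball. The sheets of an embedded cover are therefore ordered, and a connected cover has degree one.

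So $S$ is a smooth limit of least-area discs, and is itself one. Let the radius of $B$ tend to infinity. ∎

**Lemma 8.** *The cores of $\Lambda_\infty$ contain no monogon.*

*Proof.* Suppose there is one. Consider the bundle component adjacent to its vertical side. Give the base the average of the metrics on its two walls. A minimising ray going out an end of the base has an embedded half-strip neighbourhood of fixed width.

Lifting to $\mathbb H^3$ gives two disjoint parallel half-strips $\sigma_\pm$ whose separation tends to zero. Because of the monogon, they lie in the same plane leaf $L$ and face the complementary region from the same side of $L$. Join their initial edges by a fixed band in $L$. Truncating the strips at length $\ell$ gives an embedded disc $D_\ell\subset L$ of area at least $c\ell$, with $c>0$ independent of $\ell$.

The boundary of $D_\ell$ runs around the two strips in opposite directions, since their inward normals are opposite. It therefore bounds a singular disc made of two fixed discs and the vertical band between the outer edges of the strips. This disc has area $O(1)+o(\ell)$. For large $\ell$, this contradicts Lemma 7. ∎

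**Proposition 9.** *$\Lambda_n$ is essential for large $n$.*

*Proof.* It remains to check incompressibility and end-incompressibility.

Let $K$ be a core of $\Lambda_\infty$. For large $n$, the lamination $\Lambda_n$ misses $K$ outside a thin collar of its horizontal boundary. Near that boundary, the sheets of $\Lambda_n$ are locally disjoint graphs. The innermost sheets cut out a copy $K_n$ of $K$, with the same horizontal and vertical structure, in a closed complementary region of $\Lambda_n$.

Outside the $K_n$, the complement of $\Lambda_n$ is thin, by Hausdorff convergence. So it is an $I$-bundle attached along the vertical annuli. Absorb the cores of type $D^2\times I$ into this bundle. By $(*)$, the remaining annuli are $\pi_1$-injective.

Suppose a complementary region has a compressing disc, and choose one meeting these annuli minimally. The usual surgeries remove intersection circles and inessential arcs. An outermost remaining arc would cut off a monogon. There are none in the $K_n$, by Lemma 8, and none in an $I$-bundle. So the disc lies in a single piece. This is impossible, since each piece has incompressible horizontal boundary.

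Finally, the boundary of an end-compressing disc is a line in one leaf, whose two ends run along opposite walls of a thin $I$-bundle. Along this line, the co-orientation points always into the region or always out of it. But by continuity it points inward on one wall of a sufficiently thin bundle and outward on the other. So no such disc exists. ∎

**Proof of Theorem A.** Proposition 9 settles the hyperbolic case. If $M$ is Haken, a two-sided incompressible surface is a co-oriented essential lamination. By geometrisation, the only remaining case is a Seifert manifold over $S^2$ with finite first homology. There, left-orderability gives a co-oriented horizontal foliation [BRW, Theorem 1.3], which is essential. ∎

## 6. Proof of Theorem B

The group $G$ has a nontrivial left-orderable quotient, so it is left-orderable [BRW, Theorem 1.1]. Order its elements first by the value $g(0)$, breaking ties with a left order on the stabiliser of $0$. This is a left order for which $g>g'$ implies $g(0)\geq g'(0)$. Let $Z$, $\mathcal Z$ and the essential lamination $\Lambda$ be constructed from this order.

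**(1)** The smallest and largest members of $\mathcal Z$ are $\bigcap_g gZ$ and $\overline{\bigcup_g gZ}$. Both are $G$-invariant. A nonempty boundary of either would project to closed two-sided leaves of $\Lambda$, making $M$ Haken. Hence
$$\bigcap_g gZ=\emptyset,\qquad \overline{\bigcup_g gZ}=\mathbb H^3.$$

Let $\widetilde C$ be a lift of an open complementary region. Each $gZ$ either contains $\widetilde C$ or misses it. So
$$S=\{g\in G:\widetilde C\subset gZ\}$$
is a nonempty proper initial segment of $G$. It is invariant under left multiplication by the stabiliser of $\widetilde C$. The number $\sup_{g\in S}g(0)$ is therefore finite and fixed by that stabiliser, which is the fundamental group of the region.

**(2)** A subgroup of $G$ containing no non-abelian free group is trivial or infinite cyclic. By (1), this applies to $\pi_1(C)$ for every closed complementary region $C$. No leaf is compact, so $C$ is non-compact. Choose a core carrying $\pi_1(C)$ and apply $(*)$.

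If the core is $D^2\times I$, then $C=\mathbb R^2\times I$. Otherwise the core is $\pi_1$-injective and irreducible with infinite cyclic group, so it is a solid torus. Its vertical annuli are essential, and the attached bundles have half-open annuli as bases. Thus $C$ is an ideal polygon bundle over the circle, possibly a bigon bundle. The co-orientation points alternately inward and outward on the sides of the polygon.

Fill the product regions with product foliations. Fill the finitely many remaining regions with stacks of monkey saddles, asymptotic to successive sides in alternating directions. This is the standard extension of a co-oriented lamination with such complementary regions [Ca1, §1.4; Ca2, Chapter 4].

The result is a co-oriented foliation of $M$. It has no compact leaf, so it is taut. By [OS, Bo, KR], $M$ is not an L-space. ∎
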